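\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\PSL}{PSL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathbb{H}^3}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cl}{\mathcal{C}}
\newcommand{\Erg}{\mathcal{E}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Red}{\mathcal{R}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}
\title{Classification of horospherically invariant measures for degenerate Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

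\begin{abstract}
Let $\Gamma<\PSL_2(\C)$ be a finitely generated, torsion-free, geometrically infinite Kleinian group. We list all ergodic horospherically invariant Radon measures on $\PSL_2(\C)/\Gamma$, under a condition on the degenerate ends which holds for all groups of bounded geometry, for all punctured torus groups, and for incompressible ends with almost every ending lamination. An end without cusps carries exactly one measure in each dimension $s>2$, while an end with cusps carries none. Consequently the uniqueness theorem of Burger, Roblin and Winter extends to large families of geometrically infinite groups. We also show that this uniqueness can fail for exceptional ending laminations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete subgroup of $G=\PSL_2(\C)$, with quotient $\M=\Hs/\Gamma$ and limit set $\Lambda\subseteq S^2$, and put
\[
U=\left\{\begin{pmatrix}1&z\\&1\end{pmatrix}: z\in\C\right\},\qquad
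A=\left\{\begin{pmatrix}e^{t/2}&\\&e^{-t/2}\end{pmatrix}: t\in\R\right\}.
\]
Our aim is to list the $U$-ergodic and invariant Radon measures (e.i.r.m.) on $G/\Gamma$, up to scalars. Such a measure is \emph{trivial} if it lives on one $U$-orbit, based either at a parabolic fixed point or outside $\Lambda$.

For a Zariski dense geometrically finite group the list has a single non-trivial entry, by the work of Burger \cite{Burger}, Roblin \cite{Roblin} and Winter \cite{Winter}. Geometrically infinite groups can have many more. Babillot and Ledrappier \cite{BL} found continuous families on abelian covers of compact manifolds, and these families were shown to be complete by Sarig \cite{Sarig04}, Ledrappier \cite{Led} and Oh and Pan \cite{OP}.

Beyond covers, most work has concerned quasi-invariance under $A$, which reduces the problem to one about conformal measures on the sphere \cite{Sarig10,LL}. Quasi-invariance can fail for infinitely generated groups \cite{DFLM}, but Landesberg \cite{Lan} proved it for every Zariski dense finitely generated Kleinian group. What remains for these groups is to find the conformal measures.

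Here the known classification results concern the critical dimension $2$. If $\Lambda=S^2$, area is the only conformal measure of that dimension, by Thurston and Canary \cite{Canary93}. If $\Lambda\ne S^2$ and the injectivity radius of $\M$ is bounded below, so that there are no cusps, each degenerate end carries exactly one. This is due to Bishop and Jones \cite{BJlil}, after examples of Sullivan \cite{Sul81}. Anderson, Falk and Tukia \cite{AFT} attached conformal measures to ends in every dimension at which the Poincar\'e series converges. They left ergodicity open, and their measures may be atomic.

It is natural to expect that every degenerate end contributes one measure in each dimension $s>2$. We show that for typical ends this is true in the absence of cusps and false in their presence, and we determine the full list in both cases.

\subsection{Statement of the main theorem}
From now on $\Gamma$ is finitely generated and torsion-free. Remove from $\M$ its cusp neighborhoods and a relative compact core. By the Tameness Theorem \cite{Agol,CG}, the core can be chosen so that what is left is a finite union of \emph{ends} $E\cong S\times(0,\infty)$, where $S$ is a compact surface. An end is \emph{degenerate} if it is not geometrically finite, and \emph{closed} if $\partial S=\emptyset$.

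The components of $\partial S\times(0,\infty)$ are half-cylinders in the boundaries of rank one cusps. We call them the \emph{flanks} of $E$. Every rank one cusp has two flanks. Join two degenerate ends if they contain the two flanks of one cusp, and call the connected components of the resulting graph \emph{clusters}. A closed degenerate end is a cluster by itself.

A \emph{section} of $E$ is the image of a map $S\to E$ which sends $\partial S$, and nothing else, to the flanks, and which is homotopic as a map of pairs to a level surface.

\begin{dfn}
A degenerate end is \emph{narrow} if for some $D$ it has sections $\Sigma_1,\Sigma_2,\dots$ of diameter at most $D$, at mutual distances at least $2$, such that $\partial\Sigma_n$ lies within $Dn$ of the core, this last distance being measured along the flanks.
\end{dfn}

For a closed end this only asks for sections of bounded diameter arbitrarily far out. Every non-trivial $U$-e.i.r.m.\ has a \emph{dimension} $s$, which records how $A$ rescales it (see \S\ref{ss:conf}). Let $\Erg_s(\Gamma)$ be the set of those of dimension $s$.

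\begin{thm}\label{main}
Let $\Gamma$ be a finitely generated, torsion-free, geometrically infinite Kleinian group whose degenerate ends are narrow.
\begin{enumerate}
\item If $s<2$ then $\Erg_s(\Gamma)$ is empty.
\item If $\Lambda=S^2$ then $\Erg_2(\Gamma)$ consists of Haar measure. Otherwise it has exactly one element for each cluster.
\item If $s>2$ then $\Erg_s(\Gamma)$ has exactly one element for each closed degenerate end.
\end{enumerate}
\end{thm}

The next theorem shows how widely the hypothesis holds. In \S\ref{ss:lam} we define what it means for an ending lamination to have \emph{bounded averages}. This is a Diophantine condition on its subsurface coefficients which places no restriction on Dehn twisting.

\begin{thm}\label{narrow}
A degenerate end $E\cong S\times(0,\infty)$ is narrow if either
\begin{enumerate}
\item the lengths of the closed geodesics of $\M$ are bounded below; or
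\item $E$ is incompressible and its ending lamination has bounded averages.
\end{enumerate}
Almost every lamination, for the Lebesgue class on projective measured laminations, has bounded averages. If $S$ is a one-holed torus or a four-holed sphere, every ending lamination does.
\end{thm}

Recall that a \emph{punctured torus group} is a free Kleinian group on two generators whose commutator is parabolic.

\begin{cor}\label{unique}
There is exactly one non-trivial $U$-e.i.r.m.\ on $G/\Gamma$ when $\Gamma$ is
\begin{enumerate}
\item any Zariski dense punctured torus group; or
\item a singly or doubly degenerate group of a punctured surface whose ending laminations have bounded averages.
\end{enumerate}
For the doubly degenerate groups in this list it is Haar measure.
\end{cor}

For a doubly degenerate group of a closed surface, the same condition on the laminations gives Haar measure and two measures for each $s>2$. This is the list that Babillot and Ledrappier found on cyclic covers.

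Theorem \ref{main} does not cover every finitely generated group. Some hypothesis is needed, because in general the answer is not determined by the topology and the types of the ends.

\begin{thm}\label{example}
There is a doubly degenerate group $\Gamma$ of the five-punctured sphere for which $\Erg_s(\Gamma)\neq\emptyset$ for every $s>2$.
\end{thm}

\subsection{The role of the cusps}
Closed ends are handled by applying Harnack's inequality on the sections, an idea of Sullivan \cite{Sul81}. The main work concerns ends with cusps, where the sections do not separate $\M$. A geodesic can pass $n$ of them at a cost of about $2\log n$ by travelling through a cusp.

For $s>2$ we show that a single long passage through a cusp outweighs all other routes, as in the ``one big jump'' principle for heavy-tailed random walks. All of the mass then falls on parabolic points. A related effect for abelian covers of cusped surfaces was found by Ledrappier and Sarig \cite{LS}.

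For $s=2$ the situation is borderline. Brownian motion at distance $R$ along a flank crosses the cusp, before it moves down by a fixed factor, with probability of order $1/\log R$. The sum of these probabilities over all scales is the harmonic series. Its divergence makes the ends of a cluster share one measure.

\subsection{Horospherical measures and conformal measures}\label{ss:conf}
Fix $o\in\Hs$, and let $\mathsf P(z,\xi)=e^{-b_\xi(z)}$, where $b_\xi$ is the Busemann function vanishing at $o$. A finite measure $\nu$ on $S^2$ is \emph{$s$-conformal} if the measures $\nu_z=\mathsf P(z,\cdot)^s\nu$ satisfy $\gamma_*\nu_z=\nu_{\gamma z}$ for all $\gamma\in\Gamma$. Then
\[ h_\nu(z)=\int \mathsf P(z,\xi)^s\,d\nu(\xi) \]
is a function on $\M$ which is \emph{$s$-harmonic}, meaning that $\Delta h_\nu=s(s-2)h_\nu$. For $s\ge2$, every positive $s$-harmonic function on $\M$ arises from a unique $\nu$ \cite{Sul87}. Hence if $\nu$ is ergodic then $h_\nu$ is \emph{minimal}: every positive $s$-harmonic function below it is a multiple of it.

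An $s$-conformal measure determines the $U$-invariant measure $e^{st}d\nu\,dm\,dt\,du$ on $G/\Gamma$, written in the coordinates $S^2\times\mathrm{SO}(2)\times A\times U$. We use the following form of Landesberg's result.

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.2 and \S1.3]{Lan}}]\label{lan}
For $\Gamma$ finitely generated and Zariski dense, this construction is a bijection, up to scalars, from the ergodic conformal measures carried by the non-parabolic limit points onto the non-trivial $U$-e.i.r.m.
\end{thm}

The dimension of a $U$-e.i.r.m.\ is that of its conformal measure.

\subsection{Structure of the paper}
In \S\ref{s:ends} we study narrow ends and prove Theorem \ref{narrow}. Section \ref{s:pot} collects the potential theory we need and treats closed ends. Theorem \ref{main} and Corollary \ref{unique} are proved in \S\ref{s:proof}, and Theorem \ref{example} in \S\ref{s:ex}. Constants, including those implicit in $\lesssim$ and $\asymp$, may depend on $\M$ and $s$.

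\section{Narrow ends of finitely generated Kleinian groups}\label{s:ends}

\subsection{Cusps and sections}
We refer to \cite{Canary93} and \cite[\S2]{Lan} for background. Let $\M^0$ be the complement of open cusp neighborhoods with disjoint closures, $C_{rel}\subset\M^0$ the relative compact core, and $C(\M)$ the convex core. Enlarging $C_{rel}$ does not affect narrowness. We may therefore assume that the degenerate ends lie in $C(\M)$, that the other ends miss $C(\M)$, and that $o$ projects to a point of $C(\M)$ interior to $C_{rel}$.

A rank one cusp is the region $\{(x,x',y):y>1\}$ of the upper half-space, modulo a translation in $x'$. Its \emph{cylinder} is $\{y=1\}$, and we place $x=0$ in $C_{rel}$. When a particular flank is under discussion we take $x>0$ on it. An interval $I\subseteq\R$ also denotes the corresponding part of the cylinder. We use two elementary facts.
\begin{itemize}
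\item Two points of $\M^0$ at distance $r$ are joined in $\M^0$ by a path of length at most $2\sinh(r/2)$. It is obtained by projecting a geodesic out of the cusps.
\item A ball of bounded radius meets the cylinders in bounded area, since the collar $1\le y\le2$ above the intersection lies in a slightly larger ball.
\end{itemize}

A point of $\M^0\smallsetminus\Sigma$ is \emph{beyond} the section $\Sigma$ if paths in $\M^0$ from $o$ to that point have odd intersection number with $\Sigma$. All of the end except a precompact set is beyond $\Sigma$. A flank point is beyond $\Sigma$ if its $x$-coordinate exceeds those of $\partial\Sigma$ on that flank, and is not beyond $\Sigma$ if its coordinate is smaller than all of them. In an end with flanks, disjoint sections are therefore linearly ordered, and the order is the same on every flank.

\subsection{A height function}
For ends with cusps, narrowness will be used through the following lemma.

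\begin{lemma}\label{height}
Let $\cl$ be a cluster of narrow ends with flanks, and let $Z$ be their union. There is a function $\ell:\M^0\to[\frac12,\infty)$, equal to $\frac12$ off $Z$, proper on $\overline Z$ and $1$-Lipschitz along paths in $\M^0$, such that:
\begin{enumerate}
\item for some $L\geq1$, we have $x/L\le\ell\le Lx$ far out on every flank of $\cl$;
\item the integer level sets of $\ell$ lie within distance $1$ of the sections $\Sigma_n$;
\item $\int_{\{\ell\le R\}}|\nabla\ell|^2\lesssim R$ for $R\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each of the given sections $\Sigma$ of each end, let $\ell_\Sigma=\min\{1,d(\cdot,\Sigma)\}$ beyond $\Sigma$ and $\ell_\Sigma=0$ elsewhere. Put $\ell=\frac12+\sum\ell_\Sigma$. The sum is locally finite and proper on $\overline Z$. Its terms are locally constant outside the disjoint $1$-neighborhoods of the sections, which gives the Lipschitz bound and (2).

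The upper bound in (1) follows from the Lipschitz bound. For the lower bound, a flank point with $x>Dn+O(1)$ is beyond $\Sigma_1,\dots,\Sigma_n$, so $\ell\ge n-1$ there. By (1), the sections contributing to the integral in (3) meet the flanks in $\{x\lesssim R\}$. There are $O(R)$ of them, and each has a $1$-neighborhood of bounded volume.
\end{proof}

\subsection{Bounded geometry}
\begin{proof}[Proof of Theorem \ref{narrow}(1)]
Let $\widehat E$ be the union of $E$ and the parts of the cusps above its flanks. By Canary's Filling Theorem \cite{Canary96}, every point far out in $E$ lies on a simplicial hyperbolic surface properly homotopic in $\widehat E$ to a level surface. A very short loop on such a surface bounds a small disc in $\M$ or lies in a cusp. Far from $C_{rel}$ it is therefore trivial or peripheral in the surface, which is $\pi_1$-injective in $\widehat E$. By the bounded diameter lemma \cite{Bonahon,Canary96}, the surface minus its own cusps has bounded diameter. Truncating it and projecting to $\M^0$, we find that every point of $E$ is at bounded distance from a section of bounded diameter.

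Take a maximal family of these sections at mutual distances at least $2$. It is infinite, so we are done if $E$ is closed. Otherwise number the sections in order. A flank point preceding $\partial\Sigma_n$ is joined by a bounded path in $\M^0$ to some $\Sigma_m$, and if $m>n$ this path crosses $\Sigma_n$. So these flank points lie in $n$ balls of bounded radius, and have total area $O(n)$. The same holds with $\partial\Sigma_n$ and its $1$-neighborhood included. Hence $x\lesssim n$ on $\partial\Sigma_n$.
\end{proof}

\subsection{Ending laminations}\label{ss:lam}
Let $d_Y$ denote distance after projection to the curve complex of a subsurface $Y\subseteq S$. Let $[t]_a$ equal $t$ if $t\ge a$, and $0$ otherwise. Fix a pants decomposition $P$.

\begin{dfn}
An ending lamination $\lambda$ has \emph{bounded averages} if for some $a$
\[ \sum_{Y:\ d_S(P,\partial Y)\le n}[d_Y(P,\lambda)]_a=O(n), \]
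where $Y$ runs over the proper essential subsurfaces other than annuli and pairs of pants.
\end{dfn}

This does not depend on $P$. The sum is empty for the one-holed torus and the four-holed sphere.

We use two results of Masur and Minsky \cite{MM2}. The \emph{bounded geodesic image theorem} says that a geodesic in the curve complex, all of whose vertices cut $Y$, has uniformly bounded projection to $Y$. The \emph{distance formula} says that for large $a$, distance in the pants graph agrees with $\sum_Y[d_Y]_a$ up to multiplicative and additive constants. Here $Y$ is non-annular and may equal $S$.

Let $E$ be incompressible with ending lamination $\lambda$. It lifts to an end of $\mathcal N=\Hs/\pi_1(S)$. The forward part of a resolution of the hierarchy of $\mathcal N$ has the following properties; see \cite[\S5 and Lemma 7.9]{Minsky10}, \cite[\S\S6, 8]{MM2} and the summary in \cite[\S2]{BMM}.

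\begin{thm}[Masur--Minsky, Minsky]\label{hier}
There is a quasi-geodesic path $P_0,P_1,\dots$ in the pants graph whose curves have bounded length in $\mathcal N$ and converge to $\lambda$, and which satisfies $d_Y(P_0,P_i)\le d_Y(P_0,\lambda)+O(1)$ for all proper non-annular $Y$.
\end{thm}

We turn this path into sections, in the spirit of the interpolations in \cite{Minsky01,Brock}. Consider a non-elementary subgroup of $\Gamma$ with two or three given generators. If its character is bounded, then some point of $\Hs$ is moved a bounded amount by all the generators. By the Margulis lemma such a point is unique up to bounded distance, and the injectivity radius there is bounded below. We call it a \emph{center}.

Each pair of pants of $P_i$ has a center, since its character is determined by its boundary traces. The geodesic representatives of the curves of $P_i$ exit $E$. The centers lie at bounded distance from these geodesics or from their Margulis tubes, so they exit $E$ as well, up to a bounded excursion into the cusps.

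\begin{lemma}\label{pants}
For each component $c$ of $\partial S$ there are numbers $x_c(i)$, with $|x_c(i+1)-x_c(i)|\lesssim1$, such that the following hold.
\begin{enumerate}
\item The boundary curves of the pair of pants of $P_i$ containing $c$ are represented by loops of bounded length based at coordinate $x_c(i)$ on the cylinder of $c$.
\item Fix $k$. If $i$ is large and no curve belongs to all of $P_{i-k},\dots,P_{i+k}$, then $E$ has a section of diameter $O_k(1)$ which passes within $O_k(1)$ of all the centers of $P_i$, and whose boundary lies at the coordinates $x_c(i)+O_k(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a curve of $P_i\cup\partial S$, and choose a side of it. The center of the pair of pants on that side determines, up to bounded distance, a point of the cyclic cover $\Hs/\langle v\rangle$. Call it the \emph{position} of that side. If $v=c$, the height $y$ of the position is bounded above and below. Let $x_c(i)$ be its $x$-coordinate. This gives (1).

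The move $P_i\to P_{i+1}$ replaces a curve $w$ by a curve $w'$ inside a one-holed torus or four-holed sphere $W$. The traces of $w$, $w'$ and $\partial W$ are bounded. The one remaining trace coordinate of $W$ is a root of a monic quadratic in these traces, by the Fricke relation, so it is bounded too. Thus $\pi_1(W)$ has a center for generators adapted to $(w,w')$, and it serves as a center for all the pairs of pants of $P_i$ and $P_{i+1}$ inside $W$. Two consequences follow. The positions of the sides of every unchanged curve move a bounded distance, which bounds the steps of $x_c$. Moreover, the two sides of $w$ have positions at bounded distance from each other, and so do the two sides of $w'$.

Under the hypothesis of (2), the two sides of every $v\in P_i$ therefore have positions within $O_k(1)$ of each other. Map each pair of pants to a bounded neighborhood of its center. Join the two boundary loops representing $v$ by a bounded annulus in $\Hs/\langle v\rangle$, and join the peripheral loops to the cylinders. The resulting map has diameter $O_k(1)$, and it is homotopic to a level surface after precomposition with Dehn twists about $P_i$. Project it out of the cusps and push its interior slightly off the cylinders. For large $i$ it lies in $E$, and it is the required section.
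\end{proof}

\begin{proof}[Proof of the rest of Theorem \ref{narrow}]
Suppose that $\lambda$ has bounded averages, and put $n=d_S(P_0,P_i)$. By bounded geodesic image, every proper $Y$ with $d_Y(P_0,P_i)$ large has $d_S(P_0,\partial Y)\le n+O(1)$. Theorem \ref{hier} and the distance formula then give $i\lesssim n+1$.

Let $m_j=\max_{j'\le j}d_S(P_0,P_{j'k})$, with $k$ so large that $m_j\ge20j$ for large $j$. The increments of $m_j$ are bounded, so the set of $j$ with $m_j-m_{j-1}>10$ has positive lower density. For such $j$, the decomposition $P_{jk}$ shares no curve with any earlier $P_{j'k}$. Lemma \ref{pants} gives a section of bounded diameter with boundary at $x\lesssim j$.

Only boundedly many curves are represented by bounded loops near a given center. So each of these sections is within distance $2$ of boundedly many others. Selecting greedily, we obtain a $2$-separated subfamily of positive lower density. Thus $E$ is narrow.

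It remains to treat almost every $\lambda$. Let $Q_t$ be a shortest pants decomposition at time $t$ on a Teichm\"uller ray with vertical lamination $\lambda$. In the curve complex, $Q_t$ is a uniform unparametrized quasi-geodesic \cite{MM1} converging to $\lambda$ \cite{Kla}. Distances along it are therefore additive up to a bounded error per subinterval. For large $T$, a set of quadratic differentials of positive measure has $d_S(Q_0,Q_T)$ larger than twice this error. Ergodicity of the Teichm\"uller flow \cite{Masur,Veech} now gives $d_S(Q_0,Q_t)\gtrsim t$ for almost every ray and all large $t$.

Take $t$ to be a large multiple of $n$. By bounded geodesic image, $d_Y(Q_t,\lambda)$ is bounded whenever $d_S(Q_0,\partial Y)\le n$. The sum in the definition, with $P=Q_0$ and $a$ large, is then at most a multiple of the pants distance from $Q_0$ to $Q_t$, plus a constant. This is $O(t)=O(n)$ by \cite{Brock}.
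\end{proof}

\section{Conformal measures carried by the ends}\label{s:pot}

In this section $\Gamma$ is geometrically infinite, and either $s>2$, or $s=2$ and $\Lambda\ne S^2$. In both cases the Poincar\'e series $\Phi(z,w)=\sum_\gamma e^{-sd(z,\gamma w)}$ converges.

\subsection{The Green function}
We use Brownian motion $X_t$ with generator $\Delta$, killed at rate $s(s-2)$. Its Green function is
\[ \Gr(z,w)=\sum_{\gamma\in\Gamma}\frac{e^{-(s-1)d(z,\gamma w)}}{4\pi\sinh d(z,\gamma w)},\qquad\text{and we put } g=\Gr(o,\cdot). \]
Away from the pole, $\Gr(z,\cdot)\asymp\Phi(z,\cdot)$, and it is bounded by the maximum principle. Let $B_z$ be the closed ball of a fixed small radius about $z$, and let $\sigma_z$ be the projection of normalized volume on a lift of $B_z$. Then $\Gr\sigma_z\asymp\Phi(z,\cdot)$ everywhere. Harnack's inequality holds with uniform constants, as one sees by lifting to $\Hs$.

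For a closed set $K$ with hitting time $\tau_K$, write
\[ \Red_Kf(z)=\mathbb E_z\big[f(X_{\tau_K});\ \tau_K<\infty\big]. \]

Let $r$ be the nearest point retraction onto $C(\M)$. Convexity gives
\begin{equation}\label{retract}
\Phi(z,w)\asymp e^{-s\,d(w,C(\M))}\,\Phi(z,r(w))\qquad\text{for } z\in C(\M).
\end{equation}
If a flank belongs to a geometrically finite end, the convex hull of $\Lambda$ lies in a half-space $\{x\le x_0\}$. Hence
\begin{equation}\label{finiteflank}
g\lesssim(1+|x|)^{-s}\qquad\text{on the flanks of geometrically finite ends.}
\end{equation}

For $\xi\in S^2$, let $(\xi_t)_{t\geq0}$ be the projection to $\M$ of the geodesic ray from $o$ to $\xi$. On the shadow of a ball of radius $\rho$ about $\gamma z$, an $s$-conformal measure $\nu$ is comparable to $e^{-sd(o,\gamma z)}\nu_{\gamma z}$. Summing over $\gamma$ gives the usual shadow estimate
\begin{equation}\label{shadow}
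\nu\{\xi:(\xi_t)\text{ meets }B(z,\rho)\}\lesssim_\rho g(z)h_\nu(z).
\end{equation}
Since $\Phi$ converges, the same comparison and the Borel--Cantelli lemma show that $\nu$-almost every ray eventually leaves each compact set.

\subsection{Clusters}
For a cluster $\cl$, let $V_\cl$ be the part of $C(\M)$ lying in the ends of $\cl$ and in the cusps adjacent to them. It is open and closed in $C(\M)\smallsetminus C_{rel}$. Let $\Lambda_\cl$ be the set of non-parabolic limit points whose rays tend to infinity in $V_\cl$. These sets are disjoint and $\Gamma$-invariant. A ray which stays in one cusp forever ends at a parabolic point. Hence \emph{each ergodic $s$-conformal measure on the non-parabolic limit points is carried by exactly one $\Lambda_\cl$.}

The following is a version of the construction in \cite{AFT}.

\begin{lemma}\label{exist}
For every cluster $\cl$ there is a nonzero $s$-conformal measure carried by $\Lambda_\cl$ together with the parabolic points of the cusps adjacent to $\cl$.
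\end{lemma}

\begin{proof}
Let $z_n\to\infty$ in an end of $\cl$, and let $h=h_\nu$ be a subsequential limit of $\Gr(z_n,\cdot)/\Gr(z_n,o)$. These functions are uniformly bounded on $C_{rel}$, and hence on $r^{-1}(C_{rel})$ by \eqref{retract}. Put $W=C(\M)\smallsetminus(C_{rel}\cup V_\cl)$. The open set $r^{-1}(W)$ does not contain $z_n$, and its boundary lies in $r^{-1}(C_{rel})$. By the maximum principle for Green functions, $h$ is bounded on $C(\M)\smallsetminus V_\cl$. By \eqref{retract} we also have $h(\xi_t)\to0$ for $\xi\notin\Lambda$.

On the other hand, $h(\xi_t)\gtrsim e^{st}\nu(B(\xi,e^{-t}))$. Differentiating $\nu$ with respect to area shows that this has positive lower limit for $\nu$-almost every $\xi$. So $\nu$ is carried by $\Lambda$. The limit is in fact infinite almost everywhere. This is clear for $s>2$, and for $s=2$ it holds because $\Lambda\ne S^2$ has zero area \cite{Canary93,Agol,CG}. Hence almost every ray tends to infinity in $V_\cl$.
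\end{proof}

\subsection{A criterion for uniqueness}
Let $K^+$ denote the closed $1$-neighborhood of $K$.

\begin{lemma}\label{sweep}
If $K$ is compact and $\nu$-almost every ray meets $K$, then $\Red_{K^+}h_\nu(o)\gtrsim h_\nu(o)$, with a constant depending only on $s$.
\end{lemma}

\begin{proof}
Work in $\Hs$, and suppose that the ray to $\xi$ meets the preimage of $K$ at time $t$. On the unit ball $B$ about that point, $\mathsf P(\cdot,\xi)^s\asymp e^{st}$. The process started at $o$ hits $B$ with probability $\asymp e^{-st}$. So $\Red_B\mathsf P(\cdot,\xi)^s(o)\gtrsim1$. Replacing $B$ by the whole preimage of $K^+$ can only increase this. Now integrate over $\xi$.
\end{proof}

\begin{lemma}\label{criterion}
Let $K_n$ be compact sets with nonempty interior tending to infinity, and let $u_n=\Red_{K_n}1$. Suppose that every $s$-conformal probability measure $\nu$ on $\Lambda_\cl$ satisfies $\min_{K_n}h_\nu\gtrsim1/u_n(o)$, uniformly in $n$. Then at most one such measure is ergodic.
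\end{lemma}

\begin{proof}
A subsequence of $u_n/u_n(o)$ converges to a positive $s$-harmonic function $h_\infty$, which does not depend on $\nu$. Since $h_\nu\ge\Red_{K_n}h_\nu\gtrsim u_n/u_n(o)$, we get $h_\nu\gtrsim h_\infty$. If $\nu$ is ergodic, minimality gives $h_\nu=h_\infty$.
\end{proof}

\begin{prop}\label{closed}
If $\cl$ is a closed narrow end, then $\Lambda_\cl$ carries exactly one ergodic $s$-conformal probability measure.
\end{prop}

\begin{proof}
Existence follows from Lemma \ref{exist} and ergodic decomposition. Every ray to $\Lambda_\cl$ meets $\Sigma_n$, and $h_\nu$ varies by a bounded factor on $K_n=\Sigma_n^+$. So Lemma \ref{sweep} gives $1\lesssim u_n(o)\min_{K_n}h_\nu$, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{Inside a rank one cusp}
For $q=(x,x',y)$ in a rank one cusp, let $\Pi_q$ be the exit distribution on the cylinder. It has mass at most $1$, and bounded $s$-harmonic functions on the closed cusp satisfy $u(q)=\int u\,d\Pi_q$. Put $\alpha=2s-1$. Integrating the Poisson kernel along a line shows that
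\[ f_a(q)=y^s\big((x-a)^2+y^2\big)^{-\alpha/2} \]
is $s$-harmonic. It is bounded below on the annulus $[a,a+1]$, so
\begin{equation}\label{upper}
\Pi_q([a,a+1])\lesssim f_a(q).
\end{equation}

For $s=2$, let $\omega_I=\frac12\int_If_a\,da$, the harmonic measure in $\Hs$ of the strip over $I$. Let $I'$ be the middle third of a bounded interval $I$. On the cylinder outside $I$ we have $\omega_{I'}\lesssim|I|^{-2}$, so $\Pi_q(I)\ge\omega_{I'}(q)-O(|I|^{-2})$. For long intervals this gives
\begin{equation}\label{lower}
\Pi_q(I)\gtrsim1\qquad\text{if } s=2,\quad y\lesssim|I|\quad\text{and}\quad\operatorname{dist}(x,I')\lesssim y .
\end{equation}

Finally, let $p_j=(j,0,1)$ for $j\in\mathbb Z$. If $F=h_\nu$, or if $F=\Phi(z,\cdot)$ with $z\in\M^0$, then
\begin{equation}\label{convolution}
\sum_j(1+|j-i|)^{-\alpha}F(p_j)\lesssim F(p_i).
\end{equation}
Indeed, let $k(\zeta)=(1+|\zeta|^2)^{-s}$ on $\R^2$. On the plane $y=1$, the function $F$ is comparable to a constant plus the convolution of $k$ with a positive measure. Since $k*k\lesssim k$, we get $k*F\lesssim F$. Integrating out $x'$, in which $F$ is periodic, yields \eqref{convolution}.

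\section{Proof of Theorem \ref{main}}\label{s:proof}

In \S\ref{ss:super} and \S\ref{ss:crit}, $\cl$ is a cluster of narrow ends with flanks, and $Z$, $\ell$ and $L$ are as in Lemma \ref{height}.

\subsection{Dimension greater than two}\label{ss:super}

\begin{lemma}\label{decay}
If $s>2$ then $g\lesssim\ell^{-\alpha}$ on $Z$.
\end{lemma}

\begin{proof}
The mean value property of $s$-harmonic functions gives
\begin{equation}\label{mean}
g(z)\le\theta\sup_{B(z,1)}g\qquad\text{if } d(o,z)>1,\qquad\text{where }\theta=\frac{(s-1)\sinh1}{\sinh(s-1)}<1 .
\end{equation}
Fix $\varepsilon>0$ with $\theta':=\theta\big((1-\varepsilon)^{-\alpha}+\varepsilon\big)<1$. For a large constant $T$ and for $\delta>0$, put
\[ \rho=(T+\ell)^{-\alpha},\qquad Q_\delta=\sup_Z\frac g{\rho+\delta}<\infty . \]
It suffices to bound $Q_\delta$ independently of $\delta$.

Let $z\in Z$ have $t=\ell(z)\ge T$, and let $q\in B(z,1)$. We claim that if $T$ is large enough, then
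\begin{equation}\label{claim}
g(q)\le\big((1-\varepsilon)^{-\alpha}+\varepsilon\big)Q_\delta\,(\rho(z)+\delta)+C\rho(z),
\end{equation}
with $C$ independent of $\delta$. At points where $\ell\ge(1-\varepsilon)t$ we have $\rho\le(1-\varepsilon)^{-\alpha}\rho(z)$. This proves \eqref{claim} when $q\in\M^0$.

Otherwise $q$ lies at bounded height above a flank point at which $\ell=t+O(1)$, and $g(q)=\int g\,d\Pi_q$. On the part of the cylinder in $Z$ we use $g\le Q_\delta(\rho+\delta)$. The term $\delta$ contributes at most $Q_\delta\delta$. The term $\rho$ contributes at most $(1-\varepsilon)^{-\alpha}Q_\delta\rho(z)$ from the set $\{\ell\ge(1-\varepsilon)t\}$.

The rest of the cylinder is at $x$-distance at least $\varepsilon t/2$ from $q$, because $\ell$ is Lipschitz. By \eqref{upper}, each unit annulus meeting it has mass $\lesssim_\varepsilon\rho(z)$. The sum of $\rho$ over the unit annuli in $Z$ is $O(T^{1-\alpha})$ by Lemma \ref{height}(1). The sum of $g$ over the remaining annuli is finite by \eqref{finiteflank}. So the rest contributes $O_\varepsilon(Q_\delta T^{1-\alpha}+1)\rho(z)$, and \eqref{claim} follows.

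On $Z\cap\{\ell\le T\}$ we have $g/\rho\lesssim T^\alpha$. Together with \eqref{mean} and \eqref{claim}, this gives $Q_\delta\le\max\{CT^\alpha,\ \theta'Q_\delta+C\}$, which bounds $Q_\delta$.
\end{proof}

\begin{prop}\label{none}
If $s>2$, every $s$-conformal measure gives $\Lambda_\cl$ measure zero.
\end{prop}

\begin{proof}
By Lemma \ref{decay} and Lemma \ref{height}(1), $g(p_j)\lesssim j^{-\alpha}$ on each flank of $\cl$. So $\sum_jg(p_j)h_\nu(p_j)<\infty$ along these flanks, by \eqref{convolution}. Balls of a fixed radius about these points cover the flanks of $\cl$ and all the sections $\Sigma_n$. By \eqref{shadow} and the Borel--Cantelli lemma, almost every ray meets only finitely many of the balls.

However, a ray to $\Lambda_\cl$ meets infinitely many. It tends to infinity and does not remain in a cusp. So either it meets the flanks at arbitrarily late times, or it remains in one end and crosses infinitely many sections.
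\end{proof}

\subsection{Dimension two}\label{ss:crit}
Let $s=2$ and $\Lambda\ne S^2$, and write $\Dir(f)=\int|\nabla f|^2$. In a cusp,
\[ \Dir(f)=\int(f_x^2+f_{x'}^2+f_y^2)\,\frac{dx\,dx'\,dy}{y}. \]
The factor $dy/y$ is the source of all the logarithms below.

\begin{lemma}\label{energy}
Let $R\ge2$.
\begin{enumerate}
\item If $z,w$ lie on one flank and $|x(z)-x(w)|\le R$, then
\[ |\sigma_z(f)-\sigma_w(f)|^2\lesssim\frac R{\log R}\,\Dir(f). \]
\item A function on a cylinder which is $O(1/R)$-Lipschitz and supported in $\{|x|\lesssim R\}$ has a compactly supported extension to the cusp with energy $O(\log R/R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi_z(y)$ be the mean of $f$ at height $y$ over $x(z)\le x\le x(z)+1$, and put $H=2R^{1/4}$. The Cauchy--Schwarz inequality in $y$ and the local Poincar\'e inequality give $|\sigma_z(f)-\varphi_z(y)|^2\lesssim H^2\Dir(f)$ for $1\le y\le H$, and likewise for $w$. The Cauchy--Schwarz inequality in $x$ gives
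\[ \int_1^H|\varphi_z(y)-\varphi_w(y)|^2\,\frac{dy}y\lesssim R\,\Dir(f). \]
So for some $y\in[1,H]$ the squared difference is $\lesssim R\,\Dir(f)/\log H$. Add the three estimates.

(2) For $1\le y\le2$, interpolate linearly to a function of $x$ alone, namely the restriction to $x'=0$. Keep this function for $2\le y\le R$, and cut it off linearly over $R\le y\le2R$. The Euclidean gradient is $O(1/R)$ throughout.
\end{proof}

Fix an end $E$ of $\cl$. For a large integer $R$, let $\Omega_R$ be the union of $E\cap\{\ell>R\}$ and the cusps adjacent to $E$. This is an open subset of $\M$. Let $\Gr_R$ be its Green function and $\tau$ its exit time.

The time $\tau$ is almost surely finite. To see this, let $\psi$ be a cutoff equal to $1$ on $[0,1]$. Take $\psi(\ell/T)$ on $E$ and $\psi(|x|/T)$ on the rest of the adjacent cylinders, and extend to the cusps by Lemma \ref{energy}(2). As $T\to\infty$ these compactly supported functions tend to $1$, and their energies on $\Omega_R$ tend to $0$ by Lemma \ref{height}(3). This is the standard criterion for parabolicity.

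\begin{lemma}\label{green}
For every $\kappa\ge3$ there is $\varepsilon>0$ with the following property. Let $R$ be large and let $w$ be a flank point of $E$ with $3R\le\ell(w)\le\kappa R$. Then $v_w=\Gr_R\sigma_w$ satisfies
\[ v_w\lesssim_\kappa\frac R{\log R}\ \text{ on }\Omega_R,\qquad v_w\gtrsim_\kappa\frac R{\log R}\ \text{ on } I_w=[x(w)-\varepsilon R,\ x(w)+\varepsilon R]. \]
\end{lemma}

\begin{proof}
Extend $v_w$ by zero, and let $a=\sigma_w(v_w)=\Dir(v_w)$. Choose $z$ on the same flank with $\ell(z)=R/2$. The function $v_w$ vanishes on a definite fraction of $B_z$, so $\sigma_z(v_w)^2\lesssim a$. Lemma \ref{energy}(1) then gives $a^2\lesssim aR/\log R$.

Next let $\psi$ be Lipschitz, supported in $(1,\kappa+2)$ and equal to $1$ on $[2,\kappa+1]$. Let $f=\psi(\ell/R)$ on $E$ and $f=0$ on the rest of $\M^0$, and extend $f$ as in Lemma \ref{energy}(2). Then $f$ vanishes off $\Omega_R$, equals $1$ on $B_w$, and has energy $O(\log R/R)$. So
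\[ 1=\sigma_w(f)=\int\nabla f\cdot\nabla v_w\le\sqrt{\Dir(f)\,a}. \]
We conclude that $a\asymp R/\log R$.

On the ball of twice the radius of $B_w$, the function $v_w$ is the sum of a bounded potential and a nonnegative harmonic function. Harnack's inequality gives $v_w\lesssim a$ on $B_w$, and the maximum principle extends this to $\Omega_R$. For $z\in I_w$, Lemma \ref{energy}(1) gives $|\sigma_z(v_w)-a|^2\lesssim\varepsilon a^2$. So for small $\varepsilon$, superharmonicity yields $v_w(z)\ge\sigma_z(v_w)\ge a/2$.
\end{proof}

In particular, Brownian motion started in $I_w$ hits $B_w$ with probability bounded below. We can chain this estimate along a flank, and pass between the flanks of $E$ across a section. This gives:
\begin{itemize}
\item[(H)] If $z,w\in E$ lie within $D+1$ of the flanks, and $\ell(z)\asymp\ell(w)$ is large, then Brownian motion from $z$ hits $B_w$ with probability $\gtrsim1$.
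\end{itemize}

Fix an integer $b\ge4L^2$. Put $R_k=b^{2k}$ and
\[ Y_k(E)=\{z\in E:\ R_k/b\le\ell(z)\le R_k,\ \ z\text{ is within } D+1\text{ of a flank of }E\}. \]
The next lemma is the key estimate.

\begin{lemma}\label{step}
Let $k$ be large and $R=R_k$, and start Brownian motion at $w\in Y_{k+1}(E)$. Then:
\begin{enumerate}
\item $X_\tau\in Y_k(E)$ with probability at least $1-C/k$;
\item if $E'\ne E$ is a degenerate end sharing a cusp with $E$, then $X_\tau\in Y_k(E')$ with probability at least $c/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The probabilities of $X_\tau\notin Y_k(E)$ and of $X_\tau\in Y_k(E')$ are harmonic in $w$. By Harnack's inequality we may assume that $w$ is a flank point with $3R\le\ell(w)\le2b^2R$. Note that $\log R\asymp k$.

(1) Call a point of $\partial\Omega_R\smallsetminus Y_k(E)$ \emph{bad}. By Lemma \ref{height}(2), all bad points lie on the cylinders. A bad point either has $|x|\le R/4L$ or lies on a flank not in $E$.

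In each cusp adjacent to $E$, let $J$ be the union of $\{|x|\le R/2L\}$ and the flank not in $E$, if there is one. Then $\omega_J\ge\frac12$ at bad points. Put
\[ F=\omega_J\cdot\big(1-\chi(y)\eta(x)\big). \]
Here $\chi$ and $\eta$ are smooth, take values in $[0,1]$, and have bounded derivatives. The function $\chi$ equals $1$ near $y=1$ and $0$ for $y\ge2$. The function $\eta$ equals $0$ within $R/4L$ of $J$ and $1$ at distance at least $R/2L$ from $J$. Thus $F$ vanishes near the flank points in $\Omega_R$, and it extends by zero to a smooth bounded function on $\Omega_R$.

For $y\le2$, at distance $t$ from $J$, both $\omega_J$ and its gradient are $O(t^{-2})$. Hence $\int|\Delta F|\lesssim1/R$ and $\sigma_w(F)\lesssim R^{-2}$. Dynkin's formula, averaged over $\sigma_w$, and Lemma \ref{green} give
\[ \tfrac12\,\mathbb P_w(X_\tau\text{ is bad})\le\sigma_w(F)+\int v_w\,|\Delta F|\lesssim\frac1{\log R}. \]

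(2) In the shared cusp, consider the box $Q=\{|x|\le R/2L,\ R\le y\le2R\}$. The part of the cylinder below it is outside $\Omega_R$. The Cauchy--Schwarz inequality on vertical lines shows that the capacity of $Q$ in $\Omega_R$ is $\gtrsim1/R$. By \eqref{lower} we have $\Pi_q(I_w)\gtrsim1$ for $q\in Q$, so $v_w\gtrsim R/\log R$ on $Q$. If $e$ is the equilibrium measure of $Q$, then
\[ \mathbb P_w(\tau_Q<\tau)=\sigma_w(\Gr_Re)=\int v_w\,de\gtrsim\frac1{\log R}. \]
The set $Y_k(E')$ contains the part $R/4L\le|x|\le R/L$ of the opposite flank. By \eqref{lower}, Brownian motion from $Q$ leaves the cusp there with probability $\gtrsim1$.
\end{proof}

Let $u\geq 0$ be superharmonic on $\M$, and let $m_k(E)=\inf_{Y_k(E)}u$. Lemma \ref{step} gives
\begin{equation}\label{recursion}
m_{k+1}(E)\ge\Big(1-\frac Ck\Big)m_k(E)+\frac ck\,m_k(E')
\end{equation}
for distinct adjacent ends $E,E'$. The inequality without the last term holds for every $E$. Taking $u=g$ we obtain, for large $k$ and a possibly larger $C$,
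\begin{equation}\label{glower}
g\gtrsim k^{-C}\qquad\text{on } Y_k(E).
\end{equation}

\begin{prop}\label{one}
If $\Lambda\ne S^2$, then $\Lambda_\cl$ carries exactly one ergodic $2$-conformal probability measure.
\end{prop}

\begin{proof}
\emph{Existence.} By Lemma \ref{exist}, it suffices to show that no $2$-conformal measure $\nu$ has an atom at a cusp adjacent to $\cl$. If it did, then $h_\nu\ge cy^2$ in that cusp for some $c>0$. Subtracting $c(y^2-1)$ inside the cusp leaves a nonnegative superharmonic function on $\M$. Its Riesz measure is a positive multiple of area on the cylinder. So $g$ would be integrable on the cylinder. This contradicts \eqref{glower}, since $Y_k(E)$ meets each flank of $E$ in area $\gtrsim R_k$.

\emph{Uniqueness.} We verify the hypothesis of Lemma \ref{criterion} for a sequence of balls $B_z$. Since $g$ is bounded on the flanks, there are flank points $z$ of $\cl$, with $\ell(z)$ arbitrarily large, such that
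\begin{equation}\label{record}
g\le2g(z)\qquad\text{at all flank points of }\cl\text{ with }\ell\ge\ell(z).
\end{equation}
Fix such a point, lying in the end $E_0$ say, and define $n$ by $R_{n-1}<\ell(z)\le R_n$. By \eqref{glower} and \eqref{record}, $g(z)\gtrsim n^{-C}$. Put $u=\Red_{B_z}1$. All constants below are independent of $z$.

Let $p$ be the number of ends in $\cl$, and let $N=2^pn$. Apply \eqref{recursion} to $u$. By (H), $m_n(E_0)\gtrsim1$. The product of the factors $1-C/k$ over $n\le k\le N$ is bounded below, so $m_k(E_0)\gtrsim1$ in this range. Suppose that $m_k(E')\gtrsim1$ for $2^jn\le k\le N$, and that $E$ is adjacent to $E'$. Then
\[ m_k(E)\gtrsim\sum_{2^jn\le i<2^{j+1}n}\frac1i\gtrsim1\qquad\text{for } 2^{j+1}n\le k\le N . \]
Since the cluster is connected, $m_N(E)\gtrsim1$ for all of its ends. Put $R=R_N$, and note that $R\ge\ell(z)^2$. By (H) and Harnack's inequality, $u\gtrsim1$ at all flank points of $\cl$ with $\ell\asymp R$.

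Let $K$ be the compact set of points of $V_\cl$ which either lie in $Z\cap\{\ell=R\}$, or lie in the closure of a cusp and satisfy
\[ R/2L\le\max\{|x|,y\}\le2LR . \]
By Lemma \ref{height}(1), $K$ separates $o$, within $C(\M)$, from the complement of a compact set in $V_\cl$. So every ray to $\Lambda_\cl$ meets $K$. We claim that
\begin{equation}\label{ancona}
u\gtrsim1\quad\text{and}\quad g\lesssim g(z)\qquad\text{on } K^+ .
\end{equation}
By Harnack's inequality it suffices to check this on $K$. The set $Z\cap\{\ell=R\}$ is at bounded distance from the flanks, where both bounds are known.

Let $q\in K$ lie in a cusp. Either $y\ge R/2L$, or $q$ lies above a flank of $\cl$ with $|x|\asymp R$, because $q\in C(\M)$. In both cases \eqref{lower} gives $u(q)\gtrsim1$. On the cylinder outside $I=\{|x|\le L\ell(z)\}$ we have $g\le2g(z)+O(\ell(z)^{-2})$, by \eqref{record} and \eqref{finiteflank}. By \eqref{upper}, $\Pi_q(I)\lesssim\ell(z)/R\le1/\ell(z)$. So $g(q)\le2g(z)+O(1/\ell(z))\lesssim g(z)$. This proves \eqref{ancona}.

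Now let $\nu$ be a $2$-conformal probability measure on $\Lambda_\cl$. Write $\Red_{K^+}h_\nu=\Gr\mu$, with $\mu$ a measure on $K^+$. Lemma \ref{sweep} and \eqref{ancona} give
\[ 1\lesssim\int g\,d\mu\lesssim g(z)\,\mu(K^+). \]
Put $a=\Gr\sigma_z(z)$. Then $\Gr\sigma_z\asymp a$ on $B_z$, so $\Gr\sigma_z\asymp au$ everywhere. In particular $g(z)\asymp a\,u(o)$. Using \eqref{ancona} once more,
\[ h_\nu(z)\ge\sigma_z(\Gr\mu)=\int\Gr\sigma_z\,d\mu\gtrsim a\,\mu(K^+)\gtrsim\frac a{g(z)}\asymp\frac1{u(o)} . \]
Lemma \ref{criterion} now applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
A finitely generated geometrically infinite group is Zariski dense. By Theorem \ref{lan}, we must count the ergodic conformal measures carried by the non-parabolic limit points.

The critical exponent of $\Gamma$ is $2$ \cite{BJdim,Canary93}, so there are none with $s<2$ \cite{Sul87}. If $\Lambda=S^2$, all positive harmonic functions on $\M$ are constant, by \cite[Theorem 9.1]{Canary93} and tameness. Area is then the only $2$-conformal measure, and it corresponds to Haar measure.

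In the remaining cases \S\ref{s:pot} applies, and each measure is carried by one set $\Lambda_\cl$. A closed end carries exactly one, by Proposition \ref{closed}. A cluster with flanks carries none if $s>2$, by Proposition \ref{none}, and exactly one if $s=2$, by Proposition \ref{one}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
Geometrically finite groups are covered by \cite{Roblin,Winter}. For all other groups in the statement, the degenerate ends are incompressible and face the whole surface. For punctured torus groups this holds because an end facing a pair of pants is geometrically finite. These ends are narrow by Theorem \ref{narrow}. None of them is closed, and they form a single cluster. Apply Theorem \ref{main}.
\end{proof}

\begin{rem}
A finitely generated group $\Gamma$ with torsion has a torsion-free normal subgroup $\Gamma'$ of finite index. The ergodic conformal measures of $\Gamma$ correspond to the $\Gamma/\Gamma'$-orbits of those of $\Gamma'$. So if Theorem \ref{main} applies to $\Gamma'$, it holds for $\Gamma$ with orbits of ends and of clusters.
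\end{rem}

\section{Proof of Theorem \ref{example}}\label{s:ex}

We construct an end in which sections of bounded diameter occur at bounded spacing, but the flanks between them are extremely long. The cusps then cease to be shortcuts.

\subsection{The group}
Let $S$ be the five-holed sphere. Each curve cuts it into a pair of pants and a four-holed sphere. Choose curves $v_0,v_1,\dots$, with consecutive curves distinct and disjoint, such that in the four-holed sphere $W_i$ bounded by $v_i$ we have
\[ d_i:=d_{W_i}(v_{i-1},v_{i+1})=\lceil e^{i^2}\rceil+C_0 . \]
If $C_0$ is large, bounded geodesic image and induction show that every geodesic from $v_0$ to $v_{i+1}$ passes through $v_i$. So $(v_i)$ is a geodesic ray. It converges to an ending lamination $\lambda$ \cite{Kla}, and $d_{W_i}(v_0,\lambda)\ge d_i-O(1)$.

Let $\Gamma$ be a doubly degenerate group with an end $E$ whose lamination is $\lambda$ \cite{Ohshika}. Then $\Lambda=S^2$, and the only cusps are the five peripheral ones. By bounded geodesic image, the main geodesic of the hierarchy contains $v_i$ for all large $i$. The path of Theorem \ref{hier} therefore eventually consists of \emph{phases}. The $i$th phase leads from $\{v_{i-1},v_i\}$ to $\{v_i,v_{i+1}\}$. It keeps $v_i$ fixed and moves the other curve along a geodesic of length $d_i$ in the curve complex of $W_i$.

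Lemma \ref{pants} with $k=1$ attaches to each $\{v_i,v_{i+1}\}$, for large $i$, a section of bounded diameter. Consecutive sections are at bounded distance, since both pass near the center of the pair of pants cut off by their common curve. Choose a maximal $2$-separated subfamily, and number it in order as $\Sigma_1,\Sigma_2,\dots$. We claim that
\begin{equation}\label{long}
d(o,\Sigma_n)\lesssim n,\qquad\text{while}\qquad x\gtrsim e^{cn^2}\ \text{ on }\partial\Sigma_n .
\end{equation}
For each $n$, some $\Sigma_a$ with $a\le n$ is at bounded distance from some $\Sigma_{a'}$ with $a'>n$. A bounded path in $\M^0$ between them meets both $\Sigma_n$ and $\Sigma_{n+1}$. This gives the first bound.

For the second, fix a boundary component $c$. For each $i$ it lies in $W_i$ or in $W_{i+1}$. During the corresponding phase, the moving curve bounds the pair of pants containing $c$. Each curve is the moving curve in at most three phases, and only boundedly many curves are represented by bounded loops at a given point of the cylinder. By Lemma \ref{pants}(1), each bounded interval therefore contains $x_c$ at only boundedly many steps of these phases.

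Suppose that the section attached to $\{v_i,v_{i+1}\}$ meets the flank of $c$ in $\{x\le T\}$, and that $d_i$ exceeds a large multiple of $T$. Then in one of the two adjacent phases $x_c$ leaves $[-2T,2T]$, so it passes near $\pm2T$. This can happen for only boundedly many $i$. Hence $O(\sqrt{\log T})$ sections meet $\{x\le T\}$, which proves \eqref{long}.

\subsection{The measures}
Fix $s>2$. Choose points $z_m$ at bounded distance from $\Sigma_m$ with $B_{z_m}\subset\M^0$, and put
\[ F_m=\Gr\sigma_{z_m}\big/\Gr\sigma_{z_m}(o). \]
Each $F_m$ is bounded. Comparison with $\Phi$ shows that $F_m\lesssim e^{sd(o,\cdot)}$ and that \eqref{convolution} holds for $F_m$, both uniformly in $m$.

Let $Z_n$ be the set of points of $\M^0$ which are not beyond $\Sigma_n$, and let $Q=\sup_{Z_n}F_m$. We claim that $Q\lesssim e^{Cn}$, uniformly in $m$. At points of $Z_n$ within a fixed distance of $\Sigma_n$ or of $z_m$, we have $F_m\lesssim e^{Cn}$ by \eqref{long}.

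At any other $z\in Z_n$, inequality \eqref{mean} holds for $F_m$. A point $q\in B(z,1)$ lies either in $Z_n$, or at bounded height above a point of a cylinder which precedes $\partial\Sigma_n$. In the second case, let $p_i$ be adjacent to $\partial\Sigma_n$ on that cylinder. By \eqref{upper} and \eqref{convolution},
\[ F_m(q)\le Q+C\sum_{j\ge i}(1+j-i)^{-\alpha}F_m(p_j)\le Q+O(F_m(p_i))\le Q+O(e^{Cn}). \]
Thus $Q\le\theta Q+O(e^{Cn})$, which proves the claim.

By the second part of \eqref{long}, it follows that $F_m\lesssim1+|x|$ on all five cylinders. By \eqref{upper}, in each cusp we have
\[ F_m(0,0,y)\lesssim\int(1+|a|)\,f_a(0,0,y)\,da\lesssim y^{3-s}. \]
A subsequence of $F_m$ converges to a positive $s$-harmonic function $h_\nu$ with the same bound. An atom of $\nu$ at the cusp would give $h_\nu\gtrsim y^s$, which is impossible. So $\nu$ is carried by the non-parabolic points of $\Lambda=S^2$, and so are almost all of its ergodic components. By Theorem \ref{lan}, $\Erg_s(\Gamma)\ne\emptyset$. \qed

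\end{document}
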